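\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{algorithm}{Algorithm}[section]
\newtheorem{remark}{Comment}[section]

\newcommand{\Ep}{\mathrm{E}}
\newcommand{\Es}{\mathrm{E}_*}
\newcommand{\En}{\mathbb{E}}
\renewcommand{\Pr}{\mathrm{P}}
\newcommand{\RR}{\mathbb{R}}
\renewcommand{\hat}{\widehat}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\sign}{sign}
\newenvironment{pf}[1]{\par\medskip\noindent{\bf Proof of #1.}\ }{\hfill$\square$\par\medskip}

\title{\bf The Sharp Sparsity Threshold for Root-$n$ Inference in High-Dimensional Quantile Regression Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much sparsity is needed for root-$n$ inference on one coefficient in a heteroscedastic quantile regression with $p$ controls, of which $s$ matter. Belloni, Chernozhukov and Kato obtained asymptotic normality under conditions that include $s\log(pn)=o(n^{1/3})$. We show that, under their smoothness assumption on the error density, $s\log(pn)=o(n^{2/5})$ is sufficient, and that it is also necessary when $p\geq n$. For a density with H\"older smoothness $\gamma\geq1$ the threshold is $n^{2\gamma/(4\gamma+1)}$, which is always below the threshold $n^{1/2}$ of mean regression. We also find the minimax rate above the threshold. The estimator uses an instrument built by multiplicative updates. Its validity requires four moments of the regressors, but no sparsity in the treatment equation and no consistent estimate of the conditional density. When these are available, it attains the efficient variance.
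\end{abstract}

\section{Introduction}

Quantile regression is often used to measure how a treatment $d$ moves the distribution of an outcome $y$ when many covariates $z$ must be held fixed. We study the partially linear model
$$
\tau\textrm{-quantile}(y\mid d,z)=d\alpha_\tau+g_\tau(z),
$$
in which $g_\tau$ is close to a linear combination of $s$ out of $p$ controls $x=X(z)$. The number of controls may exceed the sample size $n$, and the error density may depend on $(d,z)$ in an unknown way. We ask how large $s$ can be if a confidence interval for $\alpha_\tau$ is to have length of order $n^{-1/2}$.

Belloni, Chernozhukov and Kato \cite{BCK}, henceforth BCK, constructed estimators that satisfy
\begin{equation}\label{eq:normal}
\sigma_n^{-1}\sqrt n(\check\alpha_\tau-\alpha_\tau)\rightsquigarrow N(0,1)
\end{equation}
uniformly over a large class of models. Their Theorem 1 requires $s^3\log^3(pn)=o(n)$. It also requires approximate sparsity of a density-weighted regression of $d$ on $x$, sparse models for the neighboring quantiles from which the density can be estimated at a prescribed rate, and growth bounds on the largest regressor.

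We propose an estimator that is asymptotically normal as soon as
\begin{equation}\label{eq:G}
s\log(pn)=o\big(n^{2\gamma/(4\gamma+1)}\big),
\end{equation}
where $\gamma\geq1$ is the H\"older smoothness of the error density as a function of the error. The density assumption of BCK gives $\gamma=1$ and hence the exponent $2/5$. If $g_\tau$ is sparse, or approximately sparse in the $\ell_1$ sense, the other three requirements can be dropped altogether (Theorem \ref{thm:main}). Under the approximation assumptions of BCK we recover their pivotal linear representation, their efficient variance and a $\chi^2$ score test (Theorem \ref{thm:eff}). Conversely, when $p\geq n$, no estimator satisfies (\ref{eq:normal}) uniformly unless (\ref{eq:G}) holds (Corollary \ref{cor:sharp}). If in addition $s\leq p^{1/2-\varepsilon}$ and $s\log p=o(n)$, the minimax rate for $\alpha_\tau$ is
\begin{equation}\label{eq:rate}
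\frac1{\sqrt n}+\Big(\frac{s\log p}{n}\Big)^{\frac{4\gamma+1}{4\gamma+2}} .
\end{equation}
The lower bounds hold even for a randomized binary treatment and a known design distribution.

The exponent has a simple source. An orthogonal score needs an instrument that is uncorrelated with the controls after weighting by the error density. A kernel with bandwidth $h$ reveals these weighted correlations, in $s$-sparse directions, with error $h^\gamma+\sqrt{s\log p/(nh)}$. The bias of the score is this error times the error $\sqrt{s\log p/n}$ in $g_\tau$, and the best $h$ gives (\ref{eq:rate}). The main difficulty is to find such an instrument when the treatment equation is dense and cannot be estimated. In mean regression one balances the controls within the sample and conditions on the design \cite{JM}. That argument is not available here, because the kernel weights depend on the outcomes. We instead produce an instrument that balances the controls \emph{in the population}, so that it can be used on fresh data.

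Several papers have treated this problem since BCK. The methods of \cite{ZKL,BK} concern homoscedastic errors. Giessing and Wang \cite{GW} allow heteroscedasticity. They assume sub-Gaussian regressors, sparse linear quantile functions over a range of indices, and an approximately sparse solution of a dual problem. Kernel estimates of the Hessian are used in \cite{DK,YWZ,CJYZ}. The last two papers assume a row-sparse inverse Hessian, and the error bound in Theorem 1 of \cite{CJYZ}, the most recent of them, vanishes only if $s^3\log^{11/2}p=o(n^{1/4})$. The tests of \cite{JHS} rely on a minimum signal condition. For mean regression with unknown design, Cai and Guo \cite{CG} showed that the optimal length of a confidence interval is $n^{-1/2}+s\log p/n$. The rate (\ref{eq:rate}) shows that quantile regression is strictly harder. We know of no earlier lower bound of this kind, and of no earlier result that reaches (\ref{eq:G}) with an unrestricted conditional density.

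Many of our tools are borrowed. The orthogonal score is that of BCK, the kernel Hessian is Powell's \cite{Powell}, and cross-fitting follows \cite{DML}. The update rule combines the paired weights of \cite{KW}, the product update of \cite{CMS}, the betting viewpoint of \cite{OP} and truncation in the spirit of \cite{Catoni}. Enforcing many moment conditions by iterative updates is familiar from approachability and multicalibration \cite{Blackwell,HKRR}, and sequential debiasing weights appear in \cite{DJM} for adaptively collected data. Restarting from a sparsified iterate is taken from \cite{JKT}. The lower bound uses sparse mixtures as in \cite{CG}, and a product of two undetectable perturbations as in \cite{RTLV}. What we add is the population balance bound of Lemma \ref{lem:pass}, the least favorable family of Lemma \ref{lem:lfam}, and the matching rates that follow from them.

\textbf{Notation.} The law $\Pr=\Pr_n$ of one observation, and $s$ and $p$, may change with $n$. We write $w=(d,x')'\in\RR^{p+1}$, $e_1=(1,0,\dots,0)'$ and
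$$
L=\log\{n(p+1)\},\qquad \nu_n=\sqrt{sL/n},\qquad \psi(t)=\tau-1\{t\leq0\},\qquad \rho_\tau(t)=t\psi(t).
$$
The average over $i\in I$ is $\En_I$. The expectation over a fresh observation, with all estimated quantities held fixed, is $\Es$, and $\|g\|_{\Pr,q}=(\Es|g|^q)^{1/q}$. The symbol $\|\cdot\|$ denotes the Euclidean or the operator norm, and $\|\cdot\|_0$ counts nonzero entries. We write $a\lesssim b$ if $a\leq C'b$ for a constant $C'$ that does not depend on $n$ or $\Pr$, and $a\lesssim_Pb$ if $a=O_P(b)$.

\section{Setting}

Fix $\tau\in(0,1)$. The model is
\begin{equation}\label{eq:model}
y=d\alpha_\tau+x'\beta_\tau+r+\epsilon,\qquad \Pr(\epsilon\leq0\mid d,z)=\tau,
\end{equation}
where $\beta_\tau$ is sparse and $r=g_\tau(z)-x'\beta_\tau$ is the approximation error. Put $\eta_\tau=(\alpha_\tau,\beta_\tau')'$. Let $f(t\mid d,z)$ be the conditional density of $\epsilon$, and let $f=f(0\mid d,z)$.

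For a positive weight $\omega=\omega(d,z)$, the treatment equation is
\begin{equation}\label{eq:treat}
\theta_\omega=\arg\min_\theta\Ep[\omega f(d-x'\theta)^2],\qquad v=\omega(d-x'\theta_\omega).
\end{equation}
The choice $\omega=f$ gives the residual $v$ of BCK. The instrument $\iota=v/\Ep[fdv]$ satisfies the balance equation
\begin{equation}\label{eq:balance}
\Ep[f\iota w]=e_1,
\end{equation}
which makes the score $\psi(y-d\alpha-x'\beta)\iota$ insensitive to first-order errors in $\beta$. Our aim is to solve (\ref{eq:balance}) approximately, whether or not $\theta_\omega$ can be estimated.

\subsection{Methods}

The first algorithm receives independent noisy copies $A_t$ of a matrix $H$ and looks for a bounded vector $u$ with $Hu\approx e_1$. It keeps two weights for each coordinate, and one of them grows geometrically for as long as that coordinate is out of balance. Let $R,V\geq1$ be parameters, let $\Pi_R$ be the projection on the ball $\{\|u\|\leq R\}$, and let $\clip(t)=\max\{-1/2,\min(t,1/2)\}$.

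\begin{algorithm}\label{alg:pass}{\rm (Balancing pass.)}
The input is a vector $u_0\in\RR^{p+1}$ with $\|u_0\|\leq R$ and matrices $A_1,\dots,A_m$, where $L\leq m\leq n$.\\
\emph{Step 1.} Set $\kappa=\sqrt{L/(mV)}$ and $W^+_{0j}=W^-_{0j}=e^{-L}$ for $j=1,\dots,p+1$.\\
\emph{Step 2.} For $t=1,\dots,m$ set
$$
u_t=\Pi_R(u_0+W^+_{t-1}-W^-_{t-1}),\qquad
W^\pm_{tj}=W^\pm_{t-1,j}\,\frac{1\pm\clip\{\kappa(e_1-A_tu_t)_j\}}{1+L/m}.
$$
\emph{Step 3.} Return $\bar u=m^{-1}\sum_{t=1}^mu_t$.
\end{algorithm}

Split the sample into three fixed parts $I_1,I_2,I_3$, indexed modulo 3, with sizes $n_k\gtrsim n$. Let $K$ be a bounded kernel supported on $[-1,1]$, with $\int K=1$ and $\int t^jK(t)dt=0$ for integers $1\leq j<\gamma$. Write $K_h(t)=K(t/h)/h$. For $\gamma\leq2$ the uniform kernel will do.

\begin{algorithm}\label{alg:main}{\rm (Balanced score estimator on $I_k$.)}\\
\emph{Step 1.} Using $I_{k+1}$ only, choose a weight function $\hat\omega(d,z)$, for example $\hat\omega=1$, and compute
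$$
\hat\eta=(\hat\alpha,\hat\beta')'\in\arg\min_\eta\ \En_{I_{k+1}}[\rho_\tau(y_i-w_i'\eta)]+\lambda\sum_j\hat\Gamma_j|\eta_j|,
$$
where $\lambda=14\sqrt{L/n_{k+1}}$ and $\hat\Gamma_j^2=\max\{1,\En_{I_{k+1}}[w_{ij}^2]\}$.\\
\emph{Step 2.} For $i\in I_{k+2}$ form $A_i=\hat\omega(d_i,z_i)K_h(y_i-w_i'\hat\eta)w_iw_i'$.\\
\emph{Step 3.} Take disjoint blocks of $I_{k+2}$ of sizes $2^\ell$, for $\ell=\lceil\log_2L\rceil,\dots,\lfloor\log_2n_{k+2}\rfloor-1$, and run Algorithm \ref{alg:pass} on each in turn. Start the first pass at $0$. Start each later pass at the previous output, with all but its $\bar s$ largest entries in absolute value set to zero. Call the last output $\hat u$, and set $\hat\iota=\hat\omega\,w'\hat u$.\\
\emph{Step 4.} With $S_k(\alpha)=\En_{I_k}[\psi(y_i-d_i\alpha-x_i'\hat\beta)\hat\iota_i]$, return
$$
\check\alpha_k=\hat\alpha+S_k(\hat\alpha),\qquad \hat\sigma_k^2=\tau(1-\tau)\En_{I_k}[\hat\iota_i^{\,2}].
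$$
\end{algorithm}

The pooled quantities $\check\alpha_\tau$, $\hat\sigma^2$ and $S(\alpha)$ are the averages of $\check\alpha_k$, $\hat\sigma_k^2$ and $S_k(\alpha)$ over $k=1,2,3$ with weights $n_k/n$. Since $A_i$ has rank at most one, each update in Algorithm \ref{alg:pass} costs $O(p)$ operations.

\begin{remark}[Tuning parameters]\rm
Let $c$ and $C$ be the constants in the conditions of Section \ref{sec:cond}. Throughout, $\hat\omega$ takes values in $[c,C]$, $h\leq1$, and
$$
R=2/c^3,\qquad V=2+2C^4R^2h^{-1}{\textstyle\int}K^2,\qquad \bar s=\lceil nh^{2\gamma+1}/L\rceil+1 .
$$
For inference we take $h=n^{-1/(4\gamma+1)}$. The procedure then uses $\gamma$, $c$ and $C$, but it does not use $s$.
\end{remark}

\section{Theoretical Analysis}\label{sec:theory}

\subsection{Regularity Conditions}\label{sec:cond}

Fix constants $\gamma\geq1$ and $0<c\leq1\leq C$, and a sequence $\delta_n\downarrow0$.

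\medskip\noindent\textbf{Condition AS.} \textit{(i) The observations $(y_i,d_i,z_i)$ are i.i.d.\ and obey (\ref{eq:model}). (ii) For some $s\geq1$, $\|\beta_\tau\|_0\leq s$ and $\Ep[r^2]\leq Cs/n$. (iii) We have $f\geq c$. With $l=\lceil\gamma\rceil-1$, the derivatives of $t\mapsto f(t\mid d,z)$ of orders $0,\dots,l$ are bounded by $C$, and the $l$-th is H\"older continuous with exponent $\gamma-l$ and constant $C$.}

\medskip\noindent\textbf{Condition M.} \textit{For all $\xi\in\RR^{p+1}$: (i) $\Ep[(w'\xi)^2]\geq c\|\xi\|^2$ and $\Ep[(w'\xi)^4]\leq C\|\xi\|^4$; (ii) $\Ep[(w'\xi)^2r^2]\leq C\|\xi\|^2s/n$.}

\medskip
For $\gamma=1$, Condition AS(iii) asks for a bounded Lipschitz density. No smoothness in $(d,z)$ is assumed for any $\gamma$. For i.i.d.\ data and $\gamma=1$, the two conditions follow from those of the same names in BCK, with one proviso: BCK state M(ii) with $x$ in place of $w$, although their proof uses it with $w$.

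The approximation error must also be kept from biasing the estimator. One way is to restrict $r$ alone.

\medskip\noindent\textbf{Condition R.} \textit{We have $r=x'\beta^\circ+r^\circ$, where $\|\beta^\circ\|_1\leq Cs\sqrt{L/n}$ and $\|r^\circ\|_{\Pr,2}\leq\delta_nn^{-1/2}$.}

\medskip
This holds trivially in exactly sparse models, and it allows many small coefficients. The next condition involves the treatment equation and is used only in Theorem \ref{thm:eff}.

\medskip\noindent\textbf{Condition T.} \textit{There are a nonrandom weight $\omega$ with values in $[c,C]$ and a nonrandom $\theta$ with $\|\theta\|_0\leq s$ such that, for each $k$, the quantity $\pi_n=\|\theta_\omega-\theta\|+\|\hat\omega-\omega\|_{\Pr,2}$ satisfies one of the following: (a) $\pi_n=o_P(1)$ and Condition R holds; (b) $\pi_n=o_P(s^{-1/2})$ and $|\Ep[fvr]|\leq\delta_nn^{-1/2}$.}

\subsection{Main Results}

The first theorem places no restriction on $\theta_\omega$ and does not need $f$ to be estimable. It concerns a single part $I_k$, which may hold any fixed share of the sample below one.

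\begin{theorem}\label{thm:main}
Let Conditions AS, M and R hold along a sequence $\{\Pr_n\}$. Suppose that $h\to0$ and $sL\leq nh^{2\gamma+1}$. Then for each $k$
\begin{equation}\label{eq:expansion}
\check\alpha_k-\alpha_\tau=\En_{I_k}[\psi(\epsilon_i)\hat\iota_i]+O_P(h^\gamma\nu_n)+o_P(n^{-1/2}).
\end{equation}
In particular, the following statements hold.

(i) If (\ref{eq:G}) holds and $h=n^{-1/(4\gamma+1)}$, then $\hat\sigma_k+\hat\sigma_k^{-1}\lesssim_P1$,
$$
\hat\sigma_k^{-1}\sqrt{n_k}(\check\alpha_k-\alpha_\tau)\rightsquigarrow N(0,1)\qquad\text{and}\qquad n_kS_k^2(\alpha_\tau)/\hat\sigma_k^2\rightsquigarrow\chi^2(1).
$$

(ii) If $sL=o(n)$ and $h=(sL/n)^{1/(2\gamma+1)}$, then $|\check\alpha_k-\alpha_\tau|\lesssim_Pn^{-1/2}+(sL/n)^{(4\gamma+1)/(4\gamma+2)}$.
\end{theorem}

When the treatment equation is approximately sparse, the same algorithm recovers $\iota$, and pooling removes the cost of splitting the sample.

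\begin{theorem}\label{thm:eff}
Let Conditions AS, M and T and the growth condition (\ref{eq:G}) hold along a sequence $\{\Pr_n\}$, and let $h=n^{-1/(4\gamma+1)}$. Put
$$
\sigma_n^2=\frac{\tau(1-\tau)\Ep[v^2]}{(\Ep[fdv])^2},\qquad
\mathbb U_n=\frac{1}{\sqrt{n\tau(1-\tau)\Ep[v^2]}}\sum_{i=1}^n\psi(\epsilon_i)v_i .
$$
Then $\sigma_n$ is bounded and bounded away from zero, $\hat\sigma/\sigma_n=1+o_P(1)$, $\mathbb U_n\rightsquigarrow N(0,1)$, and
$$
\sigma_n^{-1}\sqrt n(\check\alpha_\tau-\alpha_\tau)=\mathbb U_n+o_P(1),\qquad nS^2(\alpha_\tau)/\hat\sigma^2=\mathbb U_n^2+o_P(1).
$$
For $\omega=f$ the variance is $\sigma_n^2=\tau(1-\tau)/\Ep[v^2]$, the efficient variance of BCK.
\end{theorem}

Both theorems hold along arbitrary sequences of laws. The Wald and score confidence regions that they yield are therefore asymptotically valid uniformly over any class of laws on which the conditions hold uniformly.

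\begin{remark}[Comparison with Theorem 1 of BCK]\rm
Take $\omega=f$, and let $\hat\omega$ be the density estimator of BCK truncated to $[c,C]$. Their Conditions AS and M give $\|\theta_\omega-\theta\|\lesssim\sqrt{s/n}=o(s^{-1/2})$ and $|\Ep[fvr]|\leq\delta_nn^{-1/2}$. Their rate for the density estimator, combined with their Condition D(ii), gives $\|\hat\omega-f\|_{\Pr,2}=o_P(s^{-1/2})$. Their hypotheses therefore imply Condition T(b), as well as (\ref{eq:G}). Under T(a), efficiency needs only consistency of the density estimate. Our results are narrower than theirs in three respects: the observations are identically distributed, the tuning uses the bounds $c$ and $C$, and we do not treat simultaneous bands. We make no claim about their estimators beyond the range that they cover.
\end{remark}

\subsection{Sharpness of the Growth Condition}

Let $\mathcal P_n$ be the set of laws that satisfy Conditions AS and M with $r=0$ and have $\|\theta_\omega\|_0\leq s$ for both $\omega=1$ and $\omega=f$. The lower bounds are thus not caused by approximation error or by a dense treatment equation. In this subsection $c$ is small enough and $C$ is large enough, depending only on $\tau$ and $\gamma$.

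\begin{theorem}\label{thm:lower}
Suppose that $p\to\infty$, $s\log p=o(n)$ and $s\leq p^{1/2-\varepsilon}$ for a fixed $\varepsilon\in(0,1/2)$. Let $\mathcal R_n$ denote the rate (\ref{eq:rate}). There is $c_*>0$ such that for all large $n$
$$
\inf_{\tilde\alpha}\sup_{\Pr\in\mathcal P_n}\Pr\big(|\tilde\alpha-\alpha_\tau|\geq c_*\mathcal R_n\big)\geq3/8,
$$
where the infimum is over all estimators. Moreover, any confidence interval with coverage at least $3/4$ on $\mathcal P_n$ has, under some $\Pr\in\mathcal P_n$, length at least $c_*\mathcal R_n$ with probability at least $1/4$.
\end{theorem}

This matches Theorem \ref{thm:main}(ii) whenever $\log n\lesssim\log p$.

\begin{corollary}[\textbf{Sharp Threshold}]\label{cor:sharp}
Let $p\geq n$. There is an estimator that satisfies (\ref{eq:normal}) uniformly over $\mathcal P_n$, for some uniformly bounded numbers $\sigma_n=\sigma_n(\Pr)>0$, if and only if $s\log p=o(n^{2\gamma/(4\gamma+1)})$. There is an estimator that is root-$n$ consistent uniformly over $\mathcal P_n$ if and only if $s\log p=O(n^{2\gamma/(4\gamma+1)})$.
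\end{corollary}

\newpage
\appendix
\begin{center}{\sc\Large Supplementary Appendix}\end{center}

\begin{quote}
Section \ref{app:disc} discusses the role of the conditional density. Section \ref{app:lemmas} states four lemmas, from which Section \ref{app:main} derives the results of the main text. Section \ref{app:aux} lists the standard inequalities that we use. Sections \ref{app:pilot}--\ref{app:lower} prove the lemmas.
\end{quote}

\section{Additional Discussion}\label{app:disc}

The gap between (\ref{eq:G}) and the threshold $n^{1/2}$ is due entirely to the unknown density. Suppose that an estimate $\hat f$ with values in $[c,C]$ is computed from $I_{k+1}$. Use it in place of $K_h(y_i-w_i'\hat\eta)$ in Algorithm \ref{alg:main}, with $V=2+2C^5R^2$ and any $\bar s\geq1$. The right sides of (\ref{eq:HJ}) and (\ref{eq:bal}) below then become $\|\hat f-f\|_{\Pr,2}$ and $\nu_n$, respectively. If $\nu_n\to0$ and $\hat f$ is consistent, the rest of that proof gives (\ref{eq:expansion}) with $h^\gamma$ replaced by $\nu_n+\|\hat f-f\|_{\Pr,2}$. With a known density, $sL=o(n^{1/2})$ is therefore enough.

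Approximate sparsity of the neighboring quantiles does not close the gap. Under each law used for the lower bounds, every conditional quantile function is uniformly within $o(\sqrt{s\log p/n})$ of a linear function of $w$ with at most $s+1$ nonzero coefficients. See Step 1 of Section \ref{app:lower}.

\section{Analysis of the Estimators}\label{app:lemmas}

\subsection{The Penalized Quantile Regression}

The following rates are those of \cite{BC}. We include a proof because we need them under fourth moments alone.

\begin{lemma}\label{lem:pilot}
Under Conditions AS and M(i), if $\nu_n\to0$, then $\|\hat\eta-\eta_\tau\|\lesssim_P\nu_n$ and $\|\hat\eta-\eta_\tau\|_1\lesssim_P\sqrt s\,\nu_n$.
\end{lemma}

\subsection{Population Balance}

\noindent\textbf{Condition PB.} \textit{The matrices $A_t$ are i.i.d. Their mean $H$ is symmetric, with eigenvalues in $[1/R,\bar C]$. For all $j$ and all $\|u\|\leq R$, $\Ep[(e_1-A_tu)_j^2]\leq V$.}

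\medskip
In the next two lemmas the implied constants depend only on $R$ and $\bar C$. The vector $u^*=H^{-1}e_1$ is not assumed to be sparse.

\begin{lemma}\label{lem:pass}
Under Condition PB, let $u_0$ be nonrandom and put $\mu=\sqrt{VL/m}$. The output of Algorithm \ref{alg:pass} satisfies
$$
\Ep\|H\bar u-e_1\|_\infty\lesssim\mu\qquad\text{and}\qquad\Ep[(\bar u-u_0)'(H\bar u-e_1)]\leq4\mu^2 .
$$
\end{lemma}

\begin{lemma}\label{lem:restart}
Under Condition PB, let $\hat u$ be the result of Step 3 of Algorithm \ref{alg:main} applied to $N$ matrices, where $8L\leq N\leq n$. Then $\|\hat u\|\leq R$ and, for every nonrandom $\tilde u$ with $\|\tilde u\|_0\leq\bar s$,
$$
\Ep\|H\hat u-e_1\|_\infty\lesssim\sqrt{VL/N},\qquad \Ep\|\hat u-u^*\|^2\lesssim\bar sVL/N+\|\tilde u-u^*\|^2 .
$$
\end{lemma}

\subsection{A Least Favorable Family}

\begin{lemma}\label{lem:lfam}
Fix $\varepsilon\in(0,1/2)$. There is $c_0>0$ with the following property. Let $p\to\infty$, let $k$ be an integer with $1\leq k\leq\min(s,p^{1/2-\varepsilon})$, and let $a=a_n>0$ satisfy $a\to0$ and $a^2\leq c_0k\log p/n$. For large $n$ there are a law $\Pr_0$ and finitely many laws $\Pr_T$, all in $\mathcal P_n$, such that
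$$
\alpha_\tau(\Pr_T)=0,\qquad\alpha_\tau(\Pr_0)\geq\tfrac12a^{(4\gamma+1)/(2\gamma+1)},
$$
and the total variation distance between $\Pr_0^n$ and the average of the $\Pr_T^n$ tends to zero.
\end{lemma}

\section{Proofs for Section \ref{sec:theory}}\label{app:main}

\begin{pf}{Theorem \ref{thm:main}}
The bandwidth condition gives $\nu_n\leq h^{\gamma+1/2}\to0$ and $s+1\leq\bar s\leq3nh^{2\gamma+1}/L$. Since $V\lesssim1/h$,
\begin{equation}\label{eq:tuning}
\bar sVL/n\lesssim h^{2\gamma}.
\end{equation}
By Condition M(i) and the Cauchy--Schwarz inequality, any function $g$ of one observation satisfies
\begin{equation}\label{eq:op}
\|\Es[g\,ww']\|\leq\sqrt C\,\|g\|_{\Pr,2}.
\end{equation}
Note also that $f(\cdot\mid d,z)$ is $C$-Lipschitz for every $\gamma\geq1$. Steps 1 and 2 do not use Condition R.

\emph{Step 1 (Balance).} Condition on the observations in $I_{k+1}$ and define
$$
\Delta=w'(\hat\eta-\eta_\tau)-r,\qquad J=\Es[\hat\omega fww'],\qquad H=\Es[\hat\omega K_h(\epsilon-\Delta)ww'].
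$$
Since $y-w'\hat\eta=\epsilon-\Delta$, the matrices $A_i$ are conditionally i.i.d.\ with mean $H$. Lemma \ref{lem:pilot} gives $\|\Delta\|_{\Pr,2}\lesssim_P\nu_n$. A Taylor expansion at $\Delta$ and the moment conditions on $K$ give
$$
\big|\Es[K_h(\epsilon-\Delta)\mid d,z]-f\big|=\Big|\int K(t)f(\Delta+ht\mid d,z)\,dt-f\Big|\lesssim h^\gamma+|\Delta| .
$$
Hence, by (\ref{eq:op}),
\begin{equation}\label{eq:HJ}
\|H-J\|\lesssim_Ph^\gamma .
\end{equation}
The eigenvalues of $J$ lie in $[c^3,C^{5/2}]$. With probability tending to one, those of $H$ therefore lie in $[1/R,2C^{5/2}]$. Moreover $\Es[K_h^2(\epsilon-\Delta)\mid d,z]\leq Ch^{-1}\int K^2$, so for $\|u\|\leq R$
$$
\Es[(e_1-Au)_j^2]\leq2+2C^3h^{-1}{\textstyle\int}K^2\cdot\Ep[w_j^2(w'u)^2]\leq V .
$$
Thus Condition PB holds conditionally, on an event that is determined by $I_{k+1}$ and has probability tending to one. Lemma \ref{lem:restart}, Markov's inequality and (\ref{eq:tuning}) yield
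\begin{equation}\label{eq:bal}
\sqrt s\,\|H\hat u-e_1\|_\infty\lesssim_Ph^\gamma .
\end{equation}
For any $\xi$ we have $|\hat u'J\xi-\xi_1|\leq\|H\hat u-e_1\|_\infty\|\xi\|_1+R\|H-J\|\|\xi\|$. It follows that
\begin{equation}\label{eq:key}
\hat u'J\xi=\xi_1+O_P(h^\gamma\nu_n)\quad\text{whenever }\|\xi\|\lesssim_P\nu_n\text{ and }\|\xi\|_1\lesssim_P\sqrt s\,\nu_n .
\end{equation}
By (\ref{eq:bal}), $e_1'H\hat u=1+o_P(1)$, so $\|\hat u\|\gtrsim1$ with probability tending to one. Since also $\|\hat u\|\leq R$, with probability tending to one
\begin{equation}\label{eq:mom}
1\lesssim\|\hat\iota\|_{\Pr,2}\leq\|\hat\iota\|_{\Pr,4}\lesssim1 .
\end{equation}

\emph{Step 2 (Expansion of the score).} Now condition on all observations outside $I_k$. Let $\tilde\alpha$ be either $\hat\alpha$ or $\alpha_\tau$, and put $\xi=(\tilde\alpha,\hat\beta')'-\eta_\tau$ and $\tilde\Delta=w'\xi-r$. Then
$$
S_k(\tilde\alpha)-\En_{I_k}[\psi(\epsilon_i)\hat\iota_i]=\En_{I_k}[\{\psi(\epsilon_i-\tilde\Delta_i)-\psi(\epsilon_i)\}\hat\iota_i].
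$$
The conditional variance of the right side is at most $C\Es[\hat\iota^{\,2}|\tilde\Delta|]/n_k\lesssim_P\nu_n/n=o(1/n)$. Because the density is Lipschitz, its conditional mean is
$$
-\Es[f\hat\iota\tilde\Delta]+O(\Es[|\hat\iota|\tilde\Delta^2])=-\hat u'J\xi+\Es[f\hat\iota r]+O(\Es[|\hat\iota|\tilde\Delta^2]).
$$
By Condition M,
$$
\Es[|\hat\iota|\tilde\Delta^2]\leq2\|\hat\iota\|_{\Pr,2}\|w'\xi\|_{\Pr,4}^2+2\|\hat\iota r\|_{\Pr,2}\|r\|_{\Pr,2}\lesssim_P\nu_n^2\leq h^\gamma\nu_n .
$$
Lemma \ref{lem:pilot} allows us to apply (\ref{eq:key}) to $\xi$. We obtain
\begin{equation}\label{eq:score}
S_k(\tilde\alpha)=\En_{I_k}[\psi(\epsilon_i)\hat\iota_i]-(\tilde\alpha-\alpha_\tau)+\Es[f\hat\iota r]+O_P(h^\gamma\nu_n)+o_P(n^{-1/2}).
\end{equation}

\emph{Step 3 (Conclusion).} Under Condition R, let $\xi^\circ=(0,\beta^{\circ\prime})'$. Then $\|\xi^\circ\|_1\lesssim\sqrt s\,\nu_n$ and $\|\xi^\circ\|\lesssim\|r-r^\circ\|_{\Pr,2}\lesssim\nu_n$. By (\ref{eq:key}),
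\begin{equation}\label{eq:approx}
\Es[f\hat\iota r]=\hat u'J\xi^\circ+\Es[f\hat\iota r^\circ]=O_P(h^\gamma\nu_n)+o_P(n^{-1/2}).
\end{equation}
Taking $\tilde\alpha=\hat\alpha$ in (\ref{eq:score}) proves (\ref{eq:expansion}).

Given the observations outside $I_k$, the variables $\psi(\epsilon_i)\hat\iota_i$, $i\in I_k$, are i.i.d.\ with mean zero and variance $\tau(1-\tau)\|\hat\iota\|_{\Pr,2}^2$. By (\ref{eq:mom}) and the Berry--Esseen theorem, their standardized sum tends to $N(0,1)$. By (\ref{eq:mom}) and Chebyshev's inequality,
\begin{equation}\label{eq:var}
\hat\sigma_k^2=\tau(1-\tau)\|\hat\iota\|_{\Pr,2}^2+o_P(1).
\end{equation}
In case (i), $nh^{2\gamma+1}=n^{2\gamma/(4\gamma+1)}\geq sL$ for large $n$, and
$$
\sqrt n\,h^\gamma\nu_n=\big(sL/n^{2\gamma/(4\gamma+1)}\big)^{1/2}\to0 .
$$
The two limits follow from (\ref{eq:score}) and (\ref{eq:approx}), with $\tilde\alpha=\hat\alpha$ and $\tilde\alpha=\alpha_\tau$ respectively. In case (ii), $h^\gamma\nu_n=(sL/n)^{(4\gamma+1)/(4\gamma+2)}$.
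\end{pf}

\begin{pf}{Theorem \ref{thm:eff}}
Steps 1 and 2 above and (\ref{eq:var}) remain valid, and $h^\gamma\nu_n=o(n^{-1/2})$. Let $J_\omega=\Ep[\omega fww']$ and $u_\omega=J_\omega^{-1}e_1$. The eigenvalues of $J_\omega$ lie in $[c^3,C^{5/2}]$, so $\|u_\omega\|$ is bounded and bounded away from zero. The normal equations for (\ref{eq:treat}) give
$$
\Ep[fdv]=\Ep[\omega f(d-x'\theta_\omega)^2]\geq c^3,\qquad u_\omega=\frac{(1,-\theta_\omega')'}{\Ep[fdv]},\qquad\iota=\omega\,w'u_\omega .
$$
Hence $\sigma_n^2=\tau(1-\tau)\Ep[\iota^2]$ is bounded and bounded away from zero, and $\Ep[\iota^4]\lesssim1$.

By (\ref{eq:op}) and (\ref{eq:HJ}), $\|H-J_\omega\|\lesssim_Ph^\gamma+\pi_n$, and the same bound holds for $\|H^{-1}e_1-u_\omega\|$. Apply Lemma \ref{lem:restart}, conditionally on $I_{k+1}$, with $\tilde u=(1,-\theta')'/\Ep[fdv]$. This vector has at most $s+1\leq\bar s$ nonzero entries. With (\ref{eq:tuning}) we get
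$$
\|\hat u-u_\omega\|\lesssim_Ph^\gamma+\pi_n .
$$
Now $\hat\iota-\iota=\hat\omega\,w'(\hat u-u_\omega)+(\hat\omega-\omega)w'u_\omega$. The weights are bounded, so $\|\hat\omega-\omega\|_{\Pr,4}\lesssim\pi_n^{1/2}$, and therefore $\|\hat\iota-\iota\|_{\Pr,2}=o_P(1)$. The average $\En_{I_k}[\psi(\epsilon_i)(\hat\iota_i-\iota_i)]$ has conditional mean zero, so it is $o_P(n^{-1/2})$. Also $\hat\sigma_k^2=\sigma_n^2+o_P(1)$ by (\ref{eq:var}).

Next we show that $\Es[f\hat\iota r]=o_P(n^{-1/2})$. Under T(a) this is (\ref{eq:approx}). Under T(b), the decomposition of $\hat\iota-\iota$ and Condition M give
\begin{align*}
|\Es[f\hat\iota r]|&\lesssim|\Ep[fvr]|+\|\hat u-u_\omega\|\,\|r\|_{\Pr,2}+\|\hat\omega-\omega\|_{\Pr,2}\|r\,w'u_\omega\|_{\Pr,2}\\
&\lesssim_P\delta_nn^{-1/2}+(h^\gamma+\pi_n)\sqrt{s/n}=o_P(n^{-1/2}).
\end{align*}
By (\ref{eq:score}), both $\check\alpha_k-\alpha_\tau$ and $S_k(\alpha_\tau)$ equal $\En_{I_k}[\psi(\epsilon_i)\iota_i]+o_P(n^{-1/2})$. The weighted average of the leading terms over $k$ is $\sigma_n\mathbb U_n/\sqrt n$, and $\mathbb U_n\rightsquigarrow N(0,1)$ by Lyapunov's theorem. Finally, $\Ep[fdv]=\Ep[v^2]$ when $\omega=f$.
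\end{pf}

\begin{pf}{Theorem \ref{thm:lower}}
Suppose that $\alpha_\tau=\alpha_0>0$ under $\Pr_0\in\mathcal P_n$, and that $\Pr_0^n$ is within total variation distance $1/4$ of a mixture of laws $\Pr^n$ with $\Pr\in\mathcal P_n$ and $\alpha_\tau=0$. The probabilities that an estimator errs by at least $\alpha_0/2$, under $\Pr_0^n$ and under the mixture, then add up to at least $3/4$. An interval with coverage $3/4$ contains both $0$ and $\alpha_0$ with $\Pr_0^n$-probability at least $1/4$. It is therefore enough to realize each term of (\ref{eq:rate}), up to a constant, as such an $\alpha_0$.

For the second term use Lemma \ref{lem:lfam} with $k=s$ and $a^2=c_0s\log p/n$. For the first, take the design of Section \ref{app:lower} and $y=d\alpha+\epsilon$, where $\epsilon$ is an independent normal error with unit variance and $\tau$-quantile zero. The values $\alpha=0$ and $\alpha=1/(2\sqrt n)$ give samples with Kullback--Leibler divergence $1/8$, and Pinsker's inequality applies.
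\end{pf}

\begin{pf}{Corollary \ref{cor:sharp}}
Since $p\geq n$, $L$ is of order $\log p$. Sufficiency follows from Theorem \ref{thm:eff} with $\hat\omega=\omega=1$, and from Theorem \ref{thm:main}(ii).

For necessity let $\gamma^*=2\gamma/(4\gamma+1)<1/2$ and $k=\min(s,\lfloor n^{\gamma^*}\rfloor)\leq p^{\gamma^*}$. Suppose that $s\log p\neq o(n^{\gamma^*})$. Along a subsequence $k\log p\gtrsim n^{\gamma^*}$, so Lemma \ref{lem:lfam} applies with $a^2=Mn^{\gamma^*-1}$ for a small constant $M>0$. It gives
$$
\sqrt n\,\alpha_\tau(\Pr_0)\geq\tfrac12M^{(4\gamma+1)/(4\gamma+2)} .
$$
If an estimator $\tilde\alpha$ satisfied (\ref{eq:normal}) uniformly, the probability of $\{\tilde\alpha\leq0\}$ would tend to $1/2$ under the mixture. Under $\Pr_0^n$ it would be $\Phi(-\sqrt n\,\alpha_\tau(\Pr_0)/\sigma_n)+o(1)$, where $\Phi$ is the standard normal distribution function, and this stays bounded away from $1/2$. That contradicts the lemma.

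If $s\log p\neq O(n^{\gamma^*})$, then $k\log p/n^{\gamma^*}\to\infty$ along a subsequence, and we may let $M\to\infty$ slowly. Then $\sqrt n\,\alpha_\tau(\Pr_0)\to\infty$, and the first paragraph of the preceding proof rules out root-$n$ consistency.
\end{pf}

\section{Auxiliary Inequalities}\label{app:aux}

Below, $\varsigma_1,\varsigma_2,\dots$ are independent uniform signs.

\medskip\noindent(I1) \emph{Symmetrization and contraction} \cite[Lemma 6.3 and Theorem 4.12]{LT}. Let $g_1,\dots,g_N$ be independent random 1-Lipschitz functions with $g_i(0)=0$, let the $w_i$ be fixed vectors, and let $D$ be a bounded set. Then
$$
\Ep\sup_{\delta\in D}\Big|\sum_i\{g_i(w_i'\delta)-\Ep g_i(w_i'\delta)\}\Big|\leq4\,\Ep\sup_{\delta\in D}\Big|\sum_i\varsigma_iw_i'\delta\Big| .
$$
Also, $\Ep\max_{j\leq q}|\sum_i\varsigma_ia_{ij}|\leq\sqrt{2\log(2q)}\max_j(\sum_ia_{ij}^2)^{1/2}$ for fixed $a_{ij}$ \cite[Section 2.5]{BLM}.

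\medskip\noindent(I2) \emph{Efron--Stein} \cite[Theorem 3.1]{BLM}. If $Z$ is a square-integrable function of independent variables and $Z_i$ is obtained by redrawing the $i$-th, then $\mathrm{Var}(Z)\leq\sum_i\Ep[(Z-Z_i)_+^2]$.

\medskip\noindent(I3) \emph{Vapnik--Chervonenkis} \cite[Theorem 12.5 and Chapter 13]{DGL}. Suppose that a class of sets picks out at most $\mathcal S$ subsets of any $N$ points. In an i.i.d.\ sample of size $N$, its empirical frequencies are all within $t$ of their expectations with probability at least $1-8\mathcal Se^{-Nt^2/32}$. For half-spaces in $\RR^k$ one may take $\mathcal S=(N+1)^{k+1}$.

\medskip\noindent(I4) \emph{Sums of signs.} If $t=\sum_j\xi_j\varsigma_j$ with $\|\xi\|=1$, the even moments of $t$ are at most those of $N(0,1)$. Hence $\Ep[t^4]\leq3$ and $\Ep[e^{a^2t^2}]\leq(1-2a^2)^{-1/2}$ for $a^2<1/2$. By H\"older's inequality, $\Ep|t|\geq3^{-1/2}$.

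\section{Proof for the Penalized Quantile Regression}\label{app:pilot}

\begin{pf}{Lemma \ref{lem:pilot}}
Write $N=n_{k+1}$, $\En=\En_{I_{k+1}}$ and $|\delta|_\Gamma=\sum_j\hat\Gamma_j|\delta_j|$. This norm dominates both $\|\delta\|_1$ and $\{\En[(w_i'\delta)^2]\}^{1/2}$. Let $\phi(t)=t^2$ for $|t|\leq1$ and $\phi(t)=2|t|-1$ otherwise. The function $\phi$ is convex, $\phi(t)/t^2$ is nonincreasing in $|t|$, and
\begin{equation}\label{eq:huber}
\phi(t+u)\leq2\phi(t)+2\phi(u),\qquad\phi(t+u)\leq\phi(t)+\phi'(t)u+u^2 .
\end{equation}

\emph{Step 1 (Curvature).} We claim that there are constants $c_1,C_1>0$ such that, with probability tending to one,
\begin{equation}\label{eq:curv}
\En[\phi(w_i'\delta)]\geq c_1\phi(\|\delta\|)-C_1\lambda^2|\delta|_\Gamma^2\quad\text{for all }\delta .
\end{equation}
We adapt the small-ball and sparsification arguments of \cite{LM,Oliveira}. By the Paley--Zygmund inequality, $\Pr(|w'\xi|\geq\sqrt{c/2}\,\|\xi\|)\geq c^2/(4C)$ for every $\xi$. For $\|\xi\|_0\leq m$ these events are unions of two half-spaces in at most $m$ coordinates, so they pick out at most $(p+1)^m(N+1)^{2m+2}\leq e^{5mL}$ subsets of $N$ points. Take $m=\lfloor c_2N/L\rfloor$ with $c_2$ a small constant; then $m\to\infty$. By (I3), with probability tending to one all these events have empirical frequency at least $c^2/(8C)$. In that case
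\begin{equation}\label{eq:sparsecurv}
\En[\phi(w_i'\xi)]\geq c_1\phi(\|\xi\|)\quad\text{for all }\|\xi\|_0\leq m .
\end{equation}

Fix such a sample and any $\delta\neq0$. Let $\xi$ be the average of $m$ independent vectors, each equal to $\sign(\delta_j)|\delta|_\Gamma e_j/\hat\Gamma_j$ with probability $\hat\Gamma_j|\delta_j|/|\delta|_\Gamma$, where $e_j$ is the $j$-th unit vector. Then $\|\xi\|_0\leq m$, $\Ep_\xi[\xi]=\delta$ and $\En[\mathrm{Var}_\xi(w_i'\xi)]\leq|\delta|_\Gamma^2/m$. Jensen's inequality, (\ref{eq:sparsecurv}) and (\ref{eq:huber}) give
$$
c_1\phi(\|\delta\|)\leq c_1\Ep_\xi\phi(\|\xi\|)\leq\Ep_\xi\En[\phi(w_i'\xi)]\leq\En[\phi(w_i'\delta)]+|\delta|_\Gamma^2/m .
$$
Since $1/m\lesssim\lambda^2$, this proves (\ref{eq:curv}).

\emph{Step 2 (The loss).} Let $Q(\delta)=\En[\rho_\tau(\epsilon_i+r_i-w_i'\delta)-\rho_\tau(\epsilon_i+r_i)]$, and let $\bar Q(\delta)$ be its expectation given all the $(d_i,z_i)$. Then
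$$
\bar Q(\delta)=\En[G_i(w_i'\delta-r_i)-G_i(-r_i)],\qquad G_i(t)=\int_0^t\{\Pr(\epsilon_i\leq u\mid d_i,z_i)-\tau\}\,du .
$$
The density is at most $C$ everywhere and at least $c/2$ on $|u|\leq c/(2C)$, so $\phi(t)\lesssim G_i(t)\lesssim t^2$. By (\ref{eq:huber}), for some $c_3,C_3>0$,
\begin{equation}\label{eq:Qbar}
\bar Q(\delta)\geq c_3\En[\phi(w_i'\delta)]-C_3\En[r_i^2].
\end{equation}
For a nonrandom $M>0$ let $Z=\sup_{|\delta|_\Gamma\leq M}|Q(\delta)-\bar Q(\delta)|$, and argue conditionally on the $(d_i,z_i)$. By (I1), $\Ep Z\leq4\sqrt2M\sqrt{L/N}$. If $\delta^*$ attains the supremum, redrawing $\epsilon_i$ lowers $Z$ by at most $2|w_i'\delta^*|/N$. So (I2) gives $\mathrm{Var}(Z)\leq4M^2/N$. By Chebyshev's inequality, with probability at least $1-4/L$,
\begin{equation}\label{eq:Z}
Z\leq7M\sqrt{L/N}=\lambda M/2 .
\end{equation}

\emph{Step 3 (Localization).} We use convexity as in \cite{vdG}. Let $T$ be the support of $\eta_\tau$ and fix $B\geq1$. By Markov's inequality, with probability $1-O(1/B)$ we have $\sum_{j\in T}\hat\Gamma_j^2\leq Bs$ and $\En[r_i^2]\leq Bs\lambda^2$. Assume these bounds, (\ref{eq:curv}) and (\ref{eq:Z}), with $M$ to be chosen below.

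Let $\delta$ lie on the segment from $0$ to $\hat\delta=\hat\eta-\eta_\tau$ and satisfy $|\delta|_\Gamma\leq M$. Convexity of the penalized loss gives
$$
Q(\delta)\leq\lambda(|\eta_\tau|_\Gamma-|\eta_\tau+\delta|_\Gamma)\leq2\lambda\sqrt{Bs}\,\|\delta\|-\lambda|\delta|_\Gamma .
$$
Combining this with (\ref{eq:curv}), (\ref{eq:Qbar}) and (\ref{eq:Z}), and writing $c_4=c_1c_3$,
$$
c_4\phi(\|\delta\|)+\lambda|\delta|_\Gamma\leq2\lambda\sqrt{Bs}\,\|\delta\|+\lambda M/2+c_3C_1\lambda^2M^2+C_3Bs\lambda^2 .
$$
Since $s\lambda^2\to0$, for large $n$ we have $2\lambda\sqrt{Bs}\,t\leq c_4\phi(t)/2+2Bs\lambda^2/c_4$ for all $t\geq0$. Choose $M=8(C_3+2/c_4)Bs\lambda$. Then $\lambda M\to0$, and for large $n$
$$
c_4\phi(\|\delta\|)/2+\lambda|\delta|_\Gamma\leq3\lambda M/4 .
$$
No point of the segment can therefore have $|\delta|_\Gamma=M$. Hence $|\hat\delta|_\Gamma<M$, and the last display applies to $\hat\delta$. It gives $\|\hat\delta\|_1\lesssim Bs\lambda$ and $\|\hat\delta\|^2\lesssim Bs\lambda^2$. Since $B$ is arbitrary and $s\lambda^2\lesssim\nu_n^2$, the lemma follows.
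\end{pf}

\section{Proofs for the Balancing Algorithm}\label{app:balance}

\begin{pf}{Lemma \ref{lem:pass}}
Let $\Ep_{t-1}$ denote expectation given $A_1,\dots,A_{t-1}$, which determine $u_t$. Put
$$
a=\frac Lm=\kappa^2V\leq1,\qquad\zeta_t=e_1-Hu_t,\qquad X_{tj}=\clip\{\kappa(e_1-A_tu_t)_j\}.
$$
For all real $x$ we have $|\clip(x)-x|\leq x^2/2$ and $|\clip(x)|\leq|x|$. Hence
\begin{equation}\label{eq:clip}
|\Ep_{t-1}X_{tj}-\kappa\zeta_{tj}|\leq a/2,\qquad\Ep_{t-1}X_{tj}^2\leq a .
\end{equation}
All weights are positive, and $\kappa m=L/\mu\leq n$.

\emph{Step 1 (The total weight stays small).} Let $Z_t=\sum_j(W^+_{tj}+W^-_{tj})$ and $D_t=W^+_{t-1}-W^-_{t-1}$. Then $Z_0=2/n$, $\|D_t\|_1\leq Z_{t-1}$, and the update rule gives $(1+a)Z_t=Z_{t-1}+D_t'X_t$. By (\ref{eq:clip}),
$$
\Ep_{t-1}Z_t\leq\frac{(1+a/2)Z_{t-1}+\kappa D_t'\zeta_t}{1+a}\leq Z_{t-1}+\frac{\kappa}{1+a}D_t'\zeta_t .
$$
By the definition of the projection, $u_0+D_t=(1+b_t)u_t$ with $b_t\geq0$, and $b_t>0$ only if $\|u_t\|=R$. In that case $u_t'\zeta_t\leq R-R^2/R=0$. In all cases, therefore,
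$$
D_t'\zeta_t\leq q(u_t),\qquad\text{where }q(u)=(u-u_0)'(e_1-Hu).
$$
The function $q$ is concave. Summing over $t$ and using Jensen's inequality,
\begin{equation}\label{eq:wealth}
0\leq\Ep Z_m\leq\frac2n+\frac{\kappa m}{1+a}\,\Ep q(\bar u).
\end{equation}
Thus $-\Ep q(\bar u)\leq4\mu/(nL)\leq4\mu^2$, which is the second claim. Since $q\lesssim1$ on the ball of radius $R$, (\ref{eq:wealth}) also gives $\Ep Z_m\lesssim n$.

\emph{Step 2 (Imbalance would make a weight large).} For $|x|\leq1/2$ we have $1/(1+x)\leq1-x+2x^2$. By (\ref{eq:clip}),
$$
\Ep_{t-1}\big[W^\pm_{t-1,j}/W^\pm_{tj}\big]\leq(1+a)(1\mp\kappa\zeta_{tj}+5a/2)\leq\exp(\mp\kappa\zeta_{tj}+4a).
$$
Let $\bar\zeta=m^{-1}\sum_t\zeta_t=e_1-H\bar u$. Iterating the last inequality shows that
$$
M_j^\pm=\frac{e^{-L}}{W^\pm_{mj}}\exp(\pm\kappa m\bar\zeta_j-4L)
$$
has expectation at most one. Taking logarithms and maximizing over $j$ and the sign,
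$$
\kappa m\|\bar\zeta\|_\infty\leq\log\sum_j(M_j^++M_j^-)+\log Z_m+5L .
$$
By Jensen's inequality and Step 1, the right side has expectation at most $\log(2p+2)+\log\Ep Z_m+5L\lesssim L$. Dividing by $\kappa m=L/\mu$ proves the first claim.
\end{pf}

\begin{pf}{Lemma \ref{lem:restart}}
Let $u^{(\ell)}$ be the output on the block of size $2^\ell$, and put $\mu_\ell^2=2^{-\ell}VL$. All starting points and outputs have norm at most $R$, so Lemma \ref{lem:pass} applies to each block conditionally on the earlier ones. The last block has more than $N/4$ elements, which proves the first bound.

Write $\mathcal E_\ell=\Ep\|u^{(\ell)}-u^*\|^2$ and $b=\|\tilde u-u^*\|$. Consider a block other than the first. Its starting point $u_0$ is a best $\bar s$-sparse approximation of $u^{(\ell-1)}$, so
$$
\|u_0-\tilde u\|_1\leq\sqrt{2\bar s}\,\|u_0-\tilde u\|\leq2\sqrt{2\bar s}\,\|u^{(\ell-1)}-\tilde u\| .
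$$
With $\xi=u^{(\ell)}-u^*$ we have $H\xi=Hu^{(\ell)}-e_1$ and
$$
\xi'H\xi=(u^{(\ell)}-u_0)'H\xi+(u_0-\tilde u)'H\xi+(\tilde u-u^*)'H\xi .
$$
By Lemma \ref{lem:pass}, the conditional expectation of the first term is at most $4\mu_\ell^2$, and that of the second is $\lesssim\mu_\ell\|u_0-\tilde u\|_1$. The third term is at most $\xi'H\xi/2+\bar Cb^2/2$. Hence
$$
\mathcal E_\ell\lesssim\mu_\ell^2+\sqrt{\bar s}\,\mu_\ell(\mathcal E_{\ell-1}^{1/2}+b)+b^2,
$$
and so $\mathcal E_\ell\leq\mathcal E_{\ell-1}/4+C_1(\bar s\mu_\ell^2+b^2)$ for a constant $C_1$. On the first block $\mu_\ell^2\geq1/2$ and $\mathcal E_\ell\leq4R^2$. Since $\mu_{\ell-1}^2=2\mu_\ell^2$, induction gives $\mathcal E_\ell\leq\max(2C_1,8R^2)(\bar s\mu_\ell^2+b^2)$ for every block.
\end{pf}

\section{Proof for the Least Favorable Family}\label{app:lower}

\begin{pf}{Lemma \ref{lem:lfam}}
Implied constants depend only on $\tau$ and $\gamma$, and $n$ is large. Let $d,z_1,\dots,z_{p-1}$ be independent uniform signs, and let $x=(1,z')'$. Then $\Ep[ww']$ is the identity and $\Ep[(w'\xi)^4]\leq3\|\xi\|^4$, so Condition M holds with $r=0$. Let $F_0$ and $\varphi_0$ be the distribution function and the density of the normal law with unit variance and $F_0(0)=\tau$. Fix an infinitely differentiable function $\Psi$, supported on $[-1,1]$, with $\Psi(u)=u$ for $|u|\leq1/2$. Put
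$$
b=a^{2/(2\gamma+1)},\qquad\text{so that }b\to0,\quad a/b\to0,\quad b^{2\gamma+1}=a^2 .
$$

\emph{Step 1 (The laws $\Pr_T$).} Form $k$ disjoint groups of $N=\lfloor(p-1)/k\rfloor$ indices each. Let $T$ range over the sets that contain one index from each group, and put $t=t_T=k^{-1/2}\sum_{j\in T}z_j$. Under $\Pr_T$, let $y=at+\epsilon$, where
$$
\Pr_T(\epsilon\leq u\mid d,z)=F_0(u)+d\sign(t)\,b^{\gamma+1}\Psi(u/b),\qquad\sign(0)=0 .
$$
The conditional density $\varphi_0(u)+d\sign(t)b^\gamma\Psi'(u/b)$ lies between $\varphi_0/2$ and $3\varphi_0/2$. By scaling, it obeys the bounds in Condition AS(iii) with constants free of $b$. Since $\Psi(0)=0$, the conditional $\tau$-quantile of $y$ is $at$. Thus $\alpha_\tau=0$ and $\|\beta_\tau\|_0=k\leq s$.

For $\omega\in\{1,f\}$, the product $\omega f$ is a function of $d\sign(t)$. It is unchanged if we flip a single $z_j$ with $j\notin T$, or if we flip all of $(d,z)$. The minimizer in (\ref{eq:treat}) is unique, so it has no intercept and is supported on $T$. Hence $\Pr_T\in\mathcal P_n$.

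The perturbation of $F_0$ is confined to $[-b,b]$, where the density is bounded below. So for every $u\in(0,1)$, the conditional $u$-quantile of $y$ is within $O(b^{\gamma+1})=o(a)$ of $F_0^{-1}(u)+at$, as stated in Section \ref{app:disc}.

\emph{Step 2 (The law $\Pr_0$).} Under $\Pr_T$, the distribution function of $y$ given $d$ alone does not depend on $T$. It equals $G_d=\bar F+d\,B$, where
$$
\bar F(q)=\Ep[F_0(q-at)],\qquad B(q)=b^{\gamma+1}\Ep[\sign(t)\Psi((q-at)/b)].
$$
Under $\Pr_0$, let $y$ have distribution function $G_d$ given $(d,z)$. Then $z$ is independent of $(y,d)$, and every conditional quantile is linear in $(1,d)$.

By Jensen's inequality, $\bar F'\geq e^{-a^2/2}\varphi_0\geq\varphi_0/2$. The density $g_d=G_d'$ therefore satisfies $\varphi_0/4\leq g_d\leq1$. It is an average of shifts of the densities in Step 1, so it inherits their smoothness bounds. Let $\bar q$ and $q_d$ be the $\tau$-quantiles of $\bar F$ and $G_d$. Both $|\bar F(0)-\tau|$ and $|G_d(0)-\tau|$ are $O(a)$, so $|\bar q|+|q_d|\lesssim a$ and $g_d(q_d)\gtrsim1$. Under $\Pr_0$, both $\beta_\tau$ and $\theta_\omega$ involve the intercept only. Thus $\Pr_0\in\mathcal P_n$ and $\alpha_\tau(\Pr_0)=(q_1-q_{-1})/2$.

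\emph{Step 3 (Separation).} Since $|\bar q|\lesssim a=o(b)$, we have $\Psi'(\bar q/b)=1$. Expand $\Psi$ at $\bar q/b$, and use $\Ep[\sign(t)]=0$, $\Ep[t^2]=1$ and (I4). This gives
$$
B(\bar q)=-ab^\gamma\{\Ep|t|+O(a/b)\}\leq-ab^\gamma/2 .
$$
So $G_1(\bar q)\leq\tau-ab^\gamma/2$ and $G_{-1}(\bar q)\geq\tau+ab^\gamma/2$. Because $g_d\leq1$, both $q_1-\bar q$ and $\bar q-q_{-1}$ are at least $ab^\gamma/2$. Hence
$$
\alpha_\tau(\Pr_0)\geq ab^\gamma/2=\tfrac12a^{(4\gamma+1)/(2\gamma+1)} .
$$

\emph{Step 4 (One observation).} Let $p_T(y\mid d,z)$ be the conditional density under $\Pr_T$, and let $\Lambda_T=p_T/g_d$ be the likelihood ratio with respect to $\Pr_0$. Write $\Ep_0$ for expectation under $\Pr_0$. The mean of $p_T(y\mid d,z)$ over $z$ is $g_d(y)$, and a mean minimizes squared error. Together with $g_d\geq\varphi_0/4$, this gives
\begin{align*}
\Ep_0[(\Lambda_T-1)^2]&\leq4\,\Ep\int\frac{\{p_T(y\mid d,z)-\varphi_0(y)\}^2}{\varphi_0(y)}\,dy\\
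&\leq8\,\Ep[e^{a^2t^2}-1]+8b^{2\gamma}\,\Ep\int\frac{\Psi'((y-at)/b)^2}{\varphi_0(y)}\,dy .
\end{align*}
The last integrand vanishes unless $|y-at|\leq b$, and there $1/\varphi_0(y)\lesssim e^{a^2t^2}$. By (I4) and $b^{2\gamma+1}=a^2$, we conclude that $\Ep_0[(\Lambda_T-1)^2]\leq C_1a^2$ for a constant $C_1$.

\emph{Step 5 (The mixture).} For fixed $(y,d)$, the ratio $\Lambda_T$ is a symmetric function of $(z_j)_{j\in T}$. It is the same function for every $T$, and it has mean one. Its Walsh expansion therefore has the form
$$
\Lambda_T=1+\sum_{\emptyset\neq U\subset T}\chi_{|U|}(y,d)\prod_{j\in U}z_j .
$$
Let $i=|T\cap T'|$. Recall that $z$ is independent of $(y,d)$ under $\Pr_0$, and note that $\binom il\leq\frac ik\binom kl$ for $l\geq1$. Then
$$
\Ep_0[\Lambda_T\Lambda_{T'}]=1+\sum_{l\geq1}\binom il\Ep_0[\chi_l^2]\leq1+\frac ik\,\Ep_0[(\Lambda_T-1)^2]\leq\exp(C_1a^2i/k).
$$
Take $c_0=\varepsilon/C_1$, so that $nC_1a^2/k\leq\varepsilon\log p$. For independent uniform $T$ and $T'$, the overlap $i$ is binomial with parameters $k$ and $1/N$, and $N\geq p/(2k)$. If $\bar\Pr$ denotes the average of the $\Pr_T^n$, then
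\begin{align*}
\int\Big(\frac{d\bar\Pr}{d\Pr_0^n}\Big)^2d\Pr_0^n&=\Ep_{T,T'}\big[(\Ep_0[\Lambda_T\Lambda_{T'}])^n\big]\leq\Ep[p^{\varepsilon i}]\leq(1+p^\varepsilon/N)^k\\
&\leq\exp(2k^2p^{\varepsilon-1})\leq\exp(2p^{-\varepsilon})\to1 .
\end{align*}
The $\chi^2$ divergence of $\bar\Pr$ from $\Pr_0^n$ thus tends to zero, and so does their total variation distance.
\end{pf}

\end{document}
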